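\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\we}{\wedge}
\newcommand{\e}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Anosov vector fields and real resonances]{Reversible Anosov vector fields
and the signature of real resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

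\begin{abstract}
Let $Z$ be an Anosov vector field that is reversed by a free involution. The resonant
states of middle degree attached to a real resonance of $Z$ carry a natural Hermitian
form. We prove that the signatures of these forms, summed over the positive axis and
corrected at $0$, compute the equivariant eta invariant of the involution. No hypothesis
is made on the resonances. For every Anosov geodesic flow in even dimension, this gives a
formula for the Euler characteristic, and a lower bound for the number of real resonances.
On surfaces, it forces twisted Fried zeta functions to have positive real zeros, at least
as many as an index of Riemann--Roch type.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper proves an index theorem for the Pollicott--Ruelle resonances of an Anosov vector
field $Z$ on a compact manifold $Y$, with coefficients in a flat bundle $F$.

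The result lies at the meeting point of three lines of work.
\begin{enumerate}
\item Fried \cite{Fried} conjectured that the value at $0$ of the dynamical zeta function
$R_{Z,F}(\sigma)$ is a Reidemeister torsion. Bismut and Shen \cite{BS} combined this value
with the resonant states at $0$ into a canonical section of $\det H(Y,F)$. They proved that
it is flat in families, and conjectured that it has norm $1$.
\item For negatively curved surfaces, Dyatlov and Zworski \cite{DZ17} showed that the order
of the zeta function at $0$ is minus the Euler characteristic. In higher dimensions this
order depends on the metric \cite{CDDP}, and Fried's conjecture in its original form can
fail \cite{BL}.
\item On locally symmetric spaces, Millson \cite{Millson} and Moscovici and Stanton
\cite{MS} expressed eta invariants in terms of closed geodesics, by means of the Selberg
trace formula.
\end{enumerate}

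One would like to know which topological invariants can be read on the resonances of
\emph{every} flow, given that multiplicities are unstable. We show that in the presence of
a time reversal, a stable count is obtained by using signatures in place of dimensions, and
the whole half-line $\sigma\ge0$ in place of the point $0$. Torsion is a regularized
determinant of the de Rham operator, while the invariant that we compute is a regularized
signature of the same operator. Our theorem is in this sense a companion of the conjecture
of \cite{BS}. It does not imply that conjecture, which is not addressed here.

\subsection{The main results}
Let $Y$ be a compact connected oriented manifold, and let $Z$ be a smooth Anosov vector
field on $Y$. Let $\iota$ be an involution without fixed points\footnote{This is an
assumption. On a surface with a reflection, the composition of the reflection with
$v\to-v$ reverses the geodesic flow and has fixed points.} such that $\iota_*Z=-Z$. Since
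$\iota$ exchanges the stable and unstable bundles, the dimension of $Y$ is odd. We write it
$n=2m+1$. Let $F$ be a flat Hermitian vector bundle, to which $\iota$ lifts as an
involution preserving the metric and the connection. The main example is the geodesic flow
on the unit tangent bundle $Y=SX$, with $\iota(x,v)=(x,-v)$.

Let $\alpha$ be a smooth real $1$-form with $i_Z\alpha=1$ and $\iota^*\alpha=-\alpha$. For
$F$-valued forms $u,v$ of degree $m$, set
\begin{equation}\label{eq:QB}
Q(u,v)=c_0\int_Y\langle du\we\iota^*v\rangle,\qquad
B(u,v)=c_0\int_Y\langle\alpha\we u\we\iota^*v\rangle .
\end{equation}
Here $c_0=1$ if $\iota$ multiplies the orientation by $(-1)^{m+1}$, as it does for geodesic
flows, and $c_0=\sqrt{-1}$ otherwise. The two forms are Hermitian.

The eta invariant of the self-adjoint operator that represents $Q$ is denoted by
$\eta_\iota(Y,F)$. It vanishes if $\iota$ reverses the orientation. For $n\equiv3\bmod4$
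and $\iota$ orientation preserving, it is, up to a universal sign, the equivariant eta
invariant of the signature operator \cite{APS2,Donnelly}. This is a topological invariant
of the involution. For trivial $F$, it is the invariant of Atiyah and Singer
\cite[Section 7]{AS}.

We call $\sigma$ a \emph{resonance} if $-\sigma$ is a pole of the meromorphic extension of
$(L_Z-z)^{-1}$. Let $\cD_\sigma^k$ be the finite dimensional space of generalized resonant
states of degree $k$ at $\sigma$, and put $\cR^k_\sigma=\cD^k_\sigma\cap\ker i_Z$. The
integrals \eqref{eq:QB} make sense on these currents. For real $\sigma$, the restriction
$B_\sigma$ of $B$ to $\cR^m_\sigma$ is nondegenerate and independent of $\alpha$. Let $Q_0$
be the restriction of $Q$ to $\cD_0^m$.

\begin{theorem}\label{thm:main}
Under the above assumptions,
\begin{equation}\label{eq:main}
2\sum_{\sigma>0}\sign B_\sigma+\sign B_0-\sign Q_0=-\eta_\iota(Y,F).
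\end{equation}
\end{theorem}

The sum is finite. We do not assume that $Z$ is contact, volume preserving or transitive,
or that $F$ is acyclic. Jordan blocks are allowed.

\begin{theorem}\label{thm:euler}
Let $X$ be a compact connected oriented Riemannian manifold of even dimension $m+1$, whose
geodesic flow is Anosov. Let $F$ be a flat Hermitian bundle on $X$, pulled back to $SX$.
Then, with a sign that depends only on $m$ and on the orientation convention,
\begin{multline}\label{eq:euler}
2\sum_{\sigma>0}\sign B_\sigma+\sign B_0-\sign Q_0\\
=\pm\big(\rk F\cdot\chi(X)-\sgn\chi(X)\cdot\dim H^0(X,F)\big).
\end{multline}
In particular,
\begin{equation}\label{eq:count}
2\sum_{\sigma\ge0}\dim\cR^m_\sigma+\dim\cR_0^{m-1}\ge\rk F\cdot|\chi(X)|-\dim H^0(X,F).
\end{equation}
\end{theorem}

The theorem applies to every negatively curved metric, without pinching or genericity
conditions. On surfaces, the resonances that we find are zeros of the zeta function. If $X$
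is an oriented surface of genus $g\ge2$, the fibre of $SX$ has order $2g-2$ in
$H_1(SX,\Z)$.

\begin{theorem}\label{thm:zeros}
Let $X$ be a compact connected oriented surface of genus $g\ge2$ with Anosov geodesic flow.
Let $F$ be a flat Hermitian line bundle on $SX$, whose holonomy along the fibre is
$e^{2\pi\sqrt{-1}\,a/(2g-2)}$, with $a$ an integer, $0<a<2g-2$. Then $R_{Z,F}$ has at least
$|g-1-a|$ zeros on $]0,+\infty[$, counted with multiplicity. Their number has the same
parity as $g-1-a$.
\end{theorem}

In constant curvature, such zeros are produced by holomorphic automorphic forms, and are
counted by the Riemann--Roch theorem \cite{Hejhal}. Theorem \ref{thm:zeros} shows that no
change of Anosov metric can drive them all off the real axis.

\subsection{The methods of proof}
We use the first order operators
\[
D_{\e,s}=d+s\,\alpha\we{}+i_Z+\e\,d^*,\qquad \e>0,\ s\ge0 .
\]
They are elliptic, and they are symmetric for the Poincar\'e pairing twisted by $\iota$.
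Hence they have an eta invariant, which changes only by spectral flow. At $s=0$, it is
$\eta_\iota(Y,F)$ up to a finite dimensional term. For large $s$, it vanishes, because
$\iota$ is free.

As $\e\to0$, the operator $D_{\e,s}^2$ is a viscous approximation of $L_Z+s$ plus a
nilpotent term. The spectral flow in $s$ therefore concentrates at the real resonances. Its
local contributions are computed by one algebraic statement, which is used twice, with the
roles of $d$ and $i_Z$ interchanged.

\subsection{Relation to earlier work}
The spectral theory of $L_Z$ that we need is due to Faure and Sj\"ostrand \cite{FS} and to
Dyatlov and Zworski \cite{DZ16}. The meromorphic continuation of $R_{Z,F}$ was proved in
\cite{GLP,DZ16}. Dang and Rivi\`ere \cite{DR} showed that the resonant states at $0$
compute cohomology, which gives lower bounds for the multiplicity of that resonance.

The use of two operators of opposite degrees, of spectral truncations and of Poincar\'e
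duality is modelled on \cite{BS}, where reversing involutions are also considered; see
also \cite{CD}. The pairing $B$ appears in \cite{CDDP}, where it governs the first
variation of the resonance $0$ on hyperbolic $3$-manifolds. In linear algebra, the numbers
$\sign B_\sigma$ are known as Krein signatures \cite{GLR}.

The approximation of resonances by viscosity comes from \cite{DZ15}, and the deformation of
$d$ by a large $1$-form goes back to Witten \cite{Witten}. Equivariant eta invariants are
related to dynamical zeta functions in \cite{Li}, in the setting of symmetric spaces. To
our knowledge, Theorems \ref{thm:main}--\ref{thm:zeros} are new in variable curvature.

\subsection{Plan of the paper}
Section \ref{sec:alg} contains the algebra of signatures. In Section \ref{sec:res}, we
recall the theory of resonances and introduce the twisted Poincar\'e pairing. Section
\ref{sec:eta} is devoted to eta invariants. The family $D_{\e,s}$ is studied at its two
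ends in Section \ref{sec:def}, and as $\e\to0$ in Section \ref{sec:visc}, where Theorem
\ref{thm:main} is proved. Geodesic flows are treated in Section \ref{sec:geo}.

\section{Hermitian forms on graded vector spaces}\label{sec:alg}
We compute here the signature of the form defined by a sum of two operators of opposite
degrees. Subsection \ref{sub:sig} lists three elementary facts, and Subsection
\ref{sub:two} contains the computation.

\subsection{Signatures}\label{sub:sig}
If $\beta$ is a Hermitian form of finite rank on a complex vector space, $\sign\beta$ is
the number of its positive squares minus the number of its negative squares.

\begin{proposition}\label{prop:lin}
\begin{enumerate}
\item If $\beta_j\to\beta$ pointwise and $\rk\beta_j\le\rk\beta<+\infty$, then
$\sign\beta_j=\sign\beta$ for large $j$.
\item Let $\beta_c$ be a smooth family of forms on a finite dimensional space, and let
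$K=\ker\beta_0$. If $\dot\beta_0|_K$ is nondegenerate, then for small $c>0$,
\[
\sign\beta_c=\sign\beta_0+\sign\dot\beta_0|_K .
\]
\item Suppose that the space is graded, and that $\beta$ pairs degree $k$ only with degree
$2l-k$. Then $\sign\beta$ is the signature of $\beta$ in degree $l$.
\end{enumerate}
\end{proposition}
\begin{proof}
A finite dimensional subspace on which $\beta$ is definite remains definite for $\beta_j$
when $j$ is large. This gives (1). In (2), $\beta_c$ is nondegenerate on a fixed complement
of $K$, and the corresponding Schur complement on $K$ is $c\dot\beta_0|_K+O(c^2)$. In (3),
the degrees other than $l$ form an orthogonal summand, on which changing the sign of the
degrees $k>l$ turns $\beta$ into $-\beta$.
\end{proof}

\subsection{Two operators of opposite degrees}\label{sub:two}
Let $\cE=\bigoplus_{k=0}^{n}\cE^k$, with $n=2m+1$. Let $\{\,,\}$ be a nondegenerate
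Hermitian form on $\cE$, which pairs $\cE^k$ only with $\cE^{n-k}$. Operators that are
self-adjoint for $\{\,,\}$ will be called \emph{symmetric}. If $E$ is a subspace that is
graded by parity, $E^+$ denotes its part of degree $\equiv m\bmod2$. An odd symmetric
operator $D$ defines a Hermitian form on $\cE^+$,
\begin{equation}
q_D(u,v)=\{Du,v\}.
\end{equation}
If $D$ has degree $1$, then $q_D$ pairs the degrees $k$ and $2m-k$. If $D$ has degree $-1$,
it pairs $k$ and $2m+2-k$, and the middle degree $m+1$ does not occur in $\cE^+$.

In the applications, $\cE$ is a space of forms or of currents. The even symmetric operators
$T$ that we consider have a resolvent which preserves $\cE$, and which is meromorphic with
polar parts of finite rank on Sobolev spaces containing the vectors of $\cE$. Let $U$ be a
disk or an annulus centred at $0$, whose boundary avoids the spectrum. The Riesz projector
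of $T$ on $U$ is then symmetric, since $U=\overline U{}^{\,\mathrm{conj}}$ is invariant
under complex conjugation. Its range is denoted by $E_U(T)$. The form $\{\,,\}$ is
nondegenerate on $E_U(T)$, and disjoint regions give orthogonal spaces.

Let $a,b$ be symmetric operators, one of degree $1$ and the other of degree $-1$. Assume
that $a^2=0$, and that $L=ab+ba$ has a resolvent $R(z)$ as above. For $c\in[0,1]$, put
\[
T_c=L+cb^2,\qquad\text{so that}\qquad(a+cb)^2=cT_c .
\]
Since $L$ preserves the degree and $b^2$ shifts it, the series
\begin{equation}\label{eq:neu}
(T_c-z)^{-1}=\sum_{j\ge0}(-c)^j\big(R(z)b^2\big)^jR(z)
\end{equation}
terminates. Thus $T_c$ has the same spectrum as $L$. Its Riesz projector $\Pi_c$ on $U$ is
a polynomial in $c$ with coefficients of finite rank, and so its rank is constant.

\begin{theorem}\label{thm:alg}
Assume that $0$ is not an eigenvalue of $L$ in $U$. Put $E=E_U(L)$ and
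$\widehat E=E_U((a+b)^2)$. Then
\begin{equation}\label{eq:alg}
\sign q_{a+b}|_{\widehat E^+}=\sign q_a|_{E^+}+\sign q_b|_{E^+\cap\ker a}.
\end{equation}
\end{theorem}
\begin{proof}
Let $E_c$ be the range of $\Pi_c$. For $c>0$, the operator $a+cb$ commutes with $\Pi_c$,
and is invertible on $E_c$. Hence $q_{a+cb}$ is nondegenerate on $E_c^+$, and its signature
does not depend on $c\in\,]0,1]$.

For small $c$, the map $\Pi_c$ identifies $E^+$ with $E^+_c$. Set
\[
\beta_c(u,v)=q_{a+cb}(\Pi_cu,\Pi_cv),\qquad u,v\in E^+ .
\]
Since $a$ commutes with $L$, it preserves $E$. The kernel of $\beta_0=q_a|_{E^+}$ is
therefore $K=E^+\cap\ker a$. If $u,v\in K$, the linear forms $q_a(u,\cdot)$ and
$q_a(v,\cdot)$ vanish on all of $\cE^+$. As $\Pi_cu=u+O(c)$, we get
$\dot\beta_0|_K=q_b|_K$.

This last form is nondegenerate. Indeed, let $u\in K$ be orthogonal to $K$ for $q_b$. For
every $y\in E$ of parity opposite to $m$, we have $ay\in K$, and so
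\[
0=q_b(u,ay)=\{abu,y\}=\{Lu,y\}.
\]
Then $Lu=0$, and $u=0$. Equation \eqref{eq:alg} now follows from Proposition
\ref{prop:lin} (2).
\end{proof}

\section{Time reversal and resonant states}\label{sec:res}
This section places the de Rham complex in the framework of Section \ref{sec:alg}. We
define the pairing in Subsection \ref{sub:pair}, recall the theory of resonances in
Subsection \ref{sub:res}, and apply Theorem \ref{thm:alg} to resonant states in Subsection
\ref{sub:B}.

\subsection{The twisted Poincar\'e pairing}\label{sub:pair}
Let $\Omega=\Omega(Y,F)$ be the space of smooth $F$-valued forms. Fix an $\iota$-invariant
Riemannian metric for which $|Z|=1$. We take $\alpha$ to be the $1$-form dual to $Z$, and
we also write $\alpha$ and $d\alpha$ for exterior multiplication by these forms. Let
$(\,,)$ be the $L^2$ product, and let $*$ denote adjoints for this product. Then
$i_Z^*=\alpha$.

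As in \cite{BS}, put $\widetilde u=(-1)^{k(k+1)/2}u$ for $u$ of degree $k$. Set
\begin{equation}
\{u,v\}=(-1)^{(m+1)(m+2)/2}c_0\int_Y\langle\widetilde u\we\iota^*v\rangle .
\end{equation}
Exchanging the two arguments of $\int_Y\widetilde u\we v$ produces the sign
$(-1)^{n(n+1)/2}=(-1)^{m+1}$. By the choice of $c_0$, the form $\{\,,\}$ is Hermitian.

For the pairing $\int_Y\widetilde u\we v$, the transposes of $d,i_Z,\alpha$ are
$d,-i_Z,-\alpha$. Also $\iota^*$ commutes with $d$, and anticommutes with $i_Z$ and
$\alpha$. It follows that $d$, $i_Z$, $\alpha$ and $L_Z=di_Z+i_Zd$ are symmetric. In degree
$m$, we have $q_d=Q$ and $q_\alpha=B$.

Define $J$ by $\{u,v\}=(Ju,v)$. Up to constants of modulus $1$ depending on the degree, $J$
is the composition of $\iota^*$ with the Hodge operator. It is unitary and self-adjoint, so
that $J^2=1$. An operator $D$ is symmetric if and only if $JD=D^*J$, and then $D^*$ is
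symmetric as well. In particular, $d^*$ is symmetric.

\subsection{Resonances}\label{sub:res}
Let $TY=\R Z\oplus T_uY\oplus T_sY$ be the Anosov splitting. Let $\cD$ be the space of
$F$-valued currents whose wave front set lies in the annihilator of $\R Z\oplus T_uY$. The
following results come from \cite{FS,DZ16,DR}. They are presented in this form in
\cite[Sections 5 and 6]{BS}.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item The resolvent $(L_Z-z)^{-1}$, defined on $L^2$ for $\Re z\ll0$, extends
meromorphically to the complex plane as an operator on $\cD$, with polar parts of finite
rank. On each bounded set of $z$, it is the resolvent of $L_Z$ on anisotropic Sobolev
spaces of large enough order.
\item The Riesz projector at $z=-\sigma$ commutes with $d$ and $i_Z$. Its range
$\cD_\sigma\subset\cD$ is exact for $i_Z$. The cohomology of $(\cD_0,d)$ is $H(Y,F)$.
\item The Fried zeta function $R_{Z,F}$ is meromorphic. Its order at $\sigma$ is
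$\sum_k(-1)^kk\dim\cD^k_\sigma$.
\end{enumerate}
\end{theorem}

There are finitely many resonances on $[0,+\infty[$. By the exactness in (2),
\begin{equation}\label{eq:dim}
\cR^k_\sigma=i_Z\cD_\sigma^{k+1},\qquad
\dim\cD^k_\sigma=\dim\cR^k_\sigma+\dim\cR^{k-1}_\sigma .
\end{equation}

If $v\in\cD$, the wave front set of $\iota^*v$ lies in the annihilator of
$\R Z\oplus T_sY$. The two annihilators meet only along the zero section. Hence $\{\,,\}$
extends to a nondegenerate form on $\cD$, and the above operators remain symmetric.

If $\Pi$ is a symmetric projector of finite rank on $\cD$, then $\Pi\Omega=\Pi\cD$. Indeed,
a vector of $\Pi\cD$ orthogonal to $\Pi\Omega$ is orthogonal to $\Omega$, and so it
vanishes.

\subsection{The forms $B_\sigma$}\label{sub:B}
Let $u,v\in\cD^m$ be annihilated by $i_Z$. A form of top degree annihilated by $i_Z$ is
zero. Therefore $B(u,v)$ does not depend on $\alpha$. Since $du-\alpha L_Zu$ is annihilated
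by $i_Z$, the same argument gives
\begin{equation}\label{eq:QBL}
Q(u,v)=B(L_Zu,v).
\end{equation}
In particular, $L_Z$ is self-adjoint for $B$ on such currents.

Let $\sigma$ be real. For $u\in\cR^m_\sigma$ and $y\in\cD_\sigma^{m+1}$, we have
$B(u,i_Zy)=\{u,y\}$. By \eqref{eq:dim}, the form $B_\sigma$ is nondegenerate.

For real $s$, put $D_{0,s}=d+s\alpha+i_Z$. Then
\begin{equation}\label{eq:D0}
D_{0,s}^2=L_Z+s+s\,d\alpha .
\end{equation}
By \eqref{eq:neu}, the spectrum of this operator consists of the numbers $s-\sigma$, where
$\sigma$ is a resonance.

\begin{proposition}\label{prop:local}
Let $\sigma\ne s$ be real. Let $U$ be a disk centred at $0$ that contains $s-\sigma$, and
whose closure contains no other point of the spectrum of $D_{0,s}^2$. Then $q_{D_{0,s}}$ is
nondegenerate on $E_U(D^2_{0,s})^+$, and its signature there is
$\sgn(s-\sigma)\sign B_\sigma$.
\end{proposition}
\begin{proof}
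We apply Theorem \ref{thm:alg} with $a=i_Z$ and $b=d+s\alpha$. Then $L=L_Z+s$ and
$E=\cD_\sigma$. By Proposition \ref{prop:lin} (3), the first term in the right-hand side of
\eqref{eq:alg} is zero, and only degree $m$ contributes to the second. By \eqref{eq:QBL},
this second term is the signature of $B((L_Z+s)\cdot,\cdot)$ on $\cR^m_\sigma$.

On this space, $L_Z+\sigma$ is nilpotent and self-adjoint for $B$. The Hermitian forms
defined by $(s-\sigma)+\tau(L_Z+\sigma)$, $0\le\tau\le1$, are thus all nondegenerate. They
have the same signature as $(s-\sigma)B_\sigma$.
\end{proof}

\section{Eta invariants}\label{sec:eta}
Since $\iota$ has no fixed point, the eta invariants that we meet have no local variation.
This is explained in Subsection \ref{sub:class}. In Subsection \ref{sub:trunc}, we compare
their jumps with signatures on spectral subspaces of $D^2$. The invariant
$\eta_\iota(Y,F)$ is defined in Subsection \ref{sub:inv}.

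\subsection{A class of self-adjoint operators}\label{sub:class}
Let $D$ be an odd symmetric elliptic differential operator of order $1$. The form $q_D$ is
represented by the operator $A=JD$ on $\Omega^+$. This operator is self-adjoint in $L^2$,
and $A^2=D^*D$. We also allow the addition to $A$ of a self-adjoint operator of finite rank
with smooth kernel. Put
\begin{equation}\label{eq:eta}
\eta(A)=\frac1{\sqrt\pi}\int_0^{+\infty}\Tr\big[Ae^{-tA^2}\big]\frac{dt}{\sqrt t},
\qquad\eta(D)=\eta(JD).
\end{equation}

If $D'$ is a differential operator, $\Tr[JD'e^{-tD^*D}]$ involves the heat kernel only at
the points $(\iota y,y)$. These stay away from the diagonal, so that this trace is
$O(t^\infty)$ as $t\to0$. After a smoothing perturbation, it remains bounded, by Duhamel's
formula. The integral \eqref{eq:eta} therefore converges.

\begin{proposition}\label{prop:var}
Let $A_\tau$ be a smooth family of such operators, and let $\delta>0$. On an interval where
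$\pm\delta$ are not eigenvalues of $A_\tau$, the quantity
\[
\eta(A_\tau)-\sum_{|\lambda|<\delta}\sgn\lambda
\]
is constant. The sum is over the eigenvalues of $A_\tau$, and $\sgn0=0$. In particular,
$\eta$ is constant along families of invertible operators.
\end{proposition}
\begin{proof}
By the variation formula for eta invariants \cite[Section 2]{APS3}, the derivative is
$-\frac2{\sqrt\pi}\lim_{t\to0}\sqrt t\,\Tr[\dot A_\tau e^{-tA_\tau^2}]$. We have just seen
that this trace is bounded.
\end{proof}

\subsection{Truncations}\label{sub:trunc}
We now assume that $D^2$ has a positive scalar principal symbol. Its spectrum is then
discrete, although it need not be real. If no eigenvalue has modulus $r>0$, let
$E_r(D^2)$ be the spectral subspace associated with the disk $|z|<r$. Put
\begin{equation}\label{eq:xi}
\xi_r(D)=\eta(D)-\sign q_D|_{E_r(D^2)^+}.
\end{equation}

\begin{proposition}\label{prop:trunc}
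Along a smooth family of operators $D$ for which $D^2$ has no eigenvalue of modulus $r$,
the number $\xi_r(D)$ is locally constant.
\end{proposition}
\begin{proof}
Let $\Pi$ be the Riesz projector on $E=E_r(D^2)^+$. It is symmetric, and the full Riesz
projector commutes with $D$. For $\kappa\ge0$, put $A_\kappa=JD+\kappa\Pi^*\Pi$. The
splitting $\Omega^+=E\oplus\ker\Pi$ is orthogonal for the form of $A_\kappa$. On $E$, this
form is $q_D+\kappa(\,,)$. On $\ker\Pi$, it is $q_D$, which is nondegenerate there. Thus
\[
\ker A_\kappa=\ker\big(q_D+\kappa(\,,)\big)|_E .
\]
The derivative $\Pi^*\Pi$ is positive definite on this kernel. As $\kappa$ increases, the
eigenvalues of $A_\kappa$ therefore cross $0$ upwards, at the same times and with the same
multiplicities as those of the form on $E$. For large $\kappa$, this form is positive
definite, $A_\kappa$ is invertible, and Proposition \ref{prop:var} gives
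\[
\eta(A_\kappa)-\eta(D)=\dim E-\sign q_D|_E .
\]
Hence $\xi_r(D)=\eta(A_\kappa)-\dim E$. Locally along the family, one large $\kappa$ can be
used for all values of the parameter. The right-hand side is then constant, by Proposition
\ref{prop:var}.
\end{proof}

\subsection{The invariant $\eta_\iota(Y,F)$}\label{sub:inv}
The operator $Jd$ preserves the coexact forms of degree $m$, on which it represents $Q$.

\begin{definition}
The eta invariant of $Jd$ on the coexact forms of degree $m$ is denoted by
$\eta_\iota(Y,F)$.
\end{definition}

For $\e>0$, we have
\begin{equation}\label{eq:eta0}
\eta(d+\e d^*)=\eta_\iota(Y,F).
\end{equation}
Indeed, $J(d+\e d^*)$ vanishes on harmonic forms. It exchanges the coexact forms of degrees
$k$ and $2m-k$, and the exact forms of degrees $k$ and $2m+2-k$. In $\Omega^+$, only the
coexact forms of degree $m$ contribute to the trace in \eqref{eq:eta}.

On these forms, $Jd$ is a constant multiple of $\iota^*\star d$, where $\star$ is the Hodge
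operator. If $\iota$ reverses the orientation, $\iota^*$ anticommutes with $Jd$, and
$\eta_\iota(Y,F)=0$. If $m$ is odd and $\iota$ preserves the orientation, $\iota^*$
commutes with $\star d$. Then $\pm\eta_\iota(Y,F)$ is the equivariant eta invariant of
$\star d$ at $\iota$, which is that of the odd signature operator \cite{APS2,Donnelly}.

\section{A deformation of the signature operator}\label{sec:def}
We introduce the family $D_{\e,s}$ in Subsection \ref{sub:fam}. Its eta invariant is
computed for large $s$ in Subsection \ref{sub:large}, and for $s=0$ in Subsection
\ref{sub:zero}. The Anosov property plays no role in this section.

\subsection{The operators $D_{\e,s}$}\label{sub:fam}
For $\e>0$ and $s\ge0$, put
\begin{equation}
D_{\e,s}=d+s\alpha+i_Z+\e d^* .
\end{equation}
This operator is odd and symmetric. Let $\square=dd^*+d^*d$ be the Hodge Laplacian. The
operators
\[
V=L_Z+L_Z^*,\qquad\Lambda=(d\alpha)^*
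\]
have order $0$. By taking adjoints in $di_Z+i_Zd=L_Z$ and in the identity
$d\circ\alpha+\alpha\circ d=d\alpha$, we get $\alpha d^*+d^*\alpha=L_Z^*$ and
$i_Zd^*+d^*i_Z=\Lambda$. Therefore
\begin{equation}\label{eq:sq}
D_{\e,s}^2=(1-\e s)L_Z+\e\square+s+s\,d\alpha+\e(sV+\Lambda).
\end{equation}
The results of Section \ref{sec:eta} thus apply to $D_{\e,s}$.

\subsection{The case where $s$ is large}\label{sub:large}
\begin{theorem}\label{thm:large}
There is $S_0\ge1$ such that for $s\ge S_0$ and $0<\e\le1/s$, we have $\eta(D_{\e,s})=0$.
\end{theorem}
\begin{proof}
Let $N$ be the operator of multiplication by $k$ in degree $k$. By \eqref{eq:sq},
\[
s^{-N/2}D^2_{\e,s}s^{N/2}=(1-\e s)L_Z+\e\square+s+d\alpha+\e s(V+\Lambda).
\]
For $0<\e s\le1$, the real part of this operator is at least $s-C$, with $C$ independent of
$\e$ and $s$. If $S_0>C$, the operators $D_{\e,s}$ are invertible on the connected region
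of the statement. By Proposition \ref{prop:var}, $\eta(D_{\e,s})$ is constant there. We may
then take $\e=1/s=h$, with $h$ as small as we wish.

The operators
\[
\tau^{-N/2}D_{\e,s}\tau^{N/2}=\tau^{-1/2}(d+s\alpha)+\tau^{1/2}(i_Z+\e d^*),
\qquad1\le\tau\le s,
\]
are symmetric, elliptic and invertible. At $\tau=s$, we obtain $s^{1/2}\mathsf D$, where
\[
\mathsf D=\alpha+i_Z+h(d+d^*).
\]
It remains to show that $\eta(\mathsf D)=0$. The operator $\mathsf D$ is self-adjoint in
$L^2$, and
\begin{equation}\label{eq:gap}
\mathsf D^2=1+h^2\square+h(V+d\alpha+\Lambda)\ge1-Ch .
\end{equation}

Let $\phi:Y\to\R^l$ be an embedding. Since $\iota$ is free,
$f=(\phi-\iota^*\phi)/|\phi-\iota^*\phi|$ is a smooth map into the unit sphere, with
$\iota^*f=-f$. Let $\gamma_1,\dots,\gamma_l$ be anticommuting self-adjoint involutions of a
finite dimensional Hermitian space $W\ne0$. We replace $F$ by $F\otimes W$, which
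multiplies $\eta(\mathsf D)$ by $\dim W$.

The operator $\Gamma=\sum f_j\gamma_j$ is a unitary involution that preserves the degree
and anticommutes with $J$. Hence
\[
\Gamma(J\mathsf D)\Gamma=-J(\Gamma\mathsf D\Gamma),\qquad\text{and so}\qquad
\eta(\mathsf D)=-\eta(\Gamma\mathsf D\Gamma).
\]
On the other hand, $\Gamma\mathsf D\Gamma-\mathsf D$ is an operator of order $0$, whose
norm is $O(h)$. By \eqref{eq:gap}, for small $h$ the segment joining $\mathsf D$ to
$\Gamma\mathsf D\Gamma$ consists of invertible operators. Proposition \ref{prop:var} gives
$\eta(\mathsf D)=\eta(\Gamma\mathsf D\Gamma)$. It follows that $\eta(\mathsf D)=0$.
\end{proof}

\subsection{The case where $s=0$}\label{sub:zero}
Fix $\e>0$. For $t\in[0,1]$, put
\[
b_t=ti_Z+\e d^*,\qquad L_t=db_t+b_td=tL_Z+\e\square .
\]
By \eqref{eq:neu}, the operators $(d+b_t)^2$ and $L_t$ have the same spectrum. If no
eigenvalue has modulus $r$, let $C_{t,r}=E_r(L_t)$. This is a finite dimensional subcomplex
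of $(\Omega,d)$.

Its cohomology is $H(Y,F)$, because $L_t$ is homotopic to $0$ and is invertible on the
complementary spectral subspace. The rank of $Q$ on $C^m_{t,r}$ is the rank of $d$ on this
space. Consequently,
\begin{equation}\label{eq:rank}
\rk Q|_{C^m_{t,r}}=\sum_{k=0}^m(-1)^{m-k}\big(\dim C^k_{t,r}-\dim H^k(Y,F)\big).
\end{equation}
By Theorem \ref{thm:known} (2), the same formula holds for $Q_0$, with $C_{t,r}$ replaced
by $\cD_0$.

\begin{theorem}\label{thm:zero}
If $L_Z+\e\square$ has no eigenvalue of modulus $r$, then
\begin{equation}\label{eq:zero}
\xi_r(D_{\e,0})=\eta_\iota(Y,F)-\sign Q|_{C^m_{1,r}} .
\end{equation}
\end{theorem}
\begin{proof}
Whenever $L_t$ has no eigenvalue of modulus $r$, set
\[
\Xi(t,r)=\xi_r(d+b_t)+\sign Q|_{C^m_{t,r}} .
\]
We first show that $\Xi$ does not depend on $r$. Let $U$ be the annulus between two
admissible radii, and apply Theorem \ref{thm:alg} with $a=d$ and $b=b_t$. By Proposition
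\ref{prop:lin} (3), the last term in \eqref{eq:alg} vanishes, and we get
\[
\sign q_{d+b_t}|_{E_U((d+b_t)^2)^+}=\sign Q|_{E_U(L_t)^m}.
\]
Both signatures are additive over spectral subspaces. When $r$ crosses the annulus, the two
terms of $\Xi$ thus change by opposite amounts.

Next, $\Xi(t,r)$ is locally constant in $t$. For its first term, this is Proposition
\ref{prop:trunc}. For the second, it follows from the fact that the rank \eqref{eq:rank} is
locally constant.

Hence $\Xi$ is constant. For $t=0$ and $r$ small, the spectral subspaces consist of
harmonic forms, on which both Hermitian forms vanish. By \eqref{eq:eta0},
$\Xi=\eta_\iota(Y,F)$. Taking $t=1$, we obtain \eqref{eq:zero}.
\end{proof}

\section{The limit of vanishing viscosity}\label{sec:visc}
In Subsection \ref{sub:stab}, we show that the spectral projectors of $D_{\e,s}^2$ converge
as $\e\to0$. In Subsection \ref{sub:proof}, we assemble the proof of Theorem
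\ref{thm:main}.

\subsection{Convergence of the spectral projectors}\label{sub:stab}
The next statement is a version with parameters of the stochastic stability theorem of
\cite{DZ15}. We include a proof, based on the construction of \cite{FS}.

Let $W$ be a smooth endomorphism of $\Lambda(T^*Y)\otimes F$, and put $P=L_Z+W$. We write
$\Psi^{k+}$ for the pseudodifferential operators of order $k+\delta$ for every $\delta>0$,
and $\|\ \|_k$ for the Sobolev norms. We use the following facts from
\cite[Theorem 1.4 and its proof, Lemma A.1]{FS}, which are recalled in
\cite[Section 5]{BS}.

Given $\varrho>0$, there is an invertible pseudodifferential operator $G$ of variable
order, with scalar principal symbol, such that the resonant spectrum of $P$ in
$|z|\le\varrho$ is its spectrum on $\cH=G^{-1}L^2$. We have
\[
GPG^{-1}-L_Z\in\Psi^{0+},\qquad G\square G^{-1}-\square\in\Psi^{1+}.
\]
Moreover, there is an operator $K$ of order $0$, microsupported in a closed cone on which
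$\langle\xi,Z\rangle\ne0$, such that for $|z|\le\varrho$ and $u\in\Omega$,
\begin{equation}\label{eq:coer}
\Re\big((GPG^{-1}+K-z)u,u\big)\ge2\|u\|^2 .
\end{equation}
Finally, $\Omega$ is a core for $GPG^{-1}$ and for its adjoint.

\begin{theorem}\label{thm:stab}
Let $\e_j>0$ tend to $0$, let $\theta_j\in\R$ tend to $1$, and let $W_j\to W$ in
$C^\infty$. Put
\[
P_j=\theta_jL_Z+\e_j\square+W_j .
\]
Assume that the circle $|z|=r<\varrho$ avoids the spectrum of $P$ on $\cH$. Then for large
$j$ it avoids the spectrum of $P_j$, and the Riesz projectors $\Pi_j$ of $P_j$ on $|z|<r$
converge to the projector $\Pi$ of $P$, in the operator norm of $\cH$. In particular,
$\rk\Pi_j=\rk\Pi$ for large $j$, and $\Pi_ju\to\Pi u$ as currents for every $u\in\Omega$.
\end{theorem}
\begin{proof}
By ellipticity, the spectrum of $P_j$ and its projectors on smooth forms are the same on
$\cH$ and on $L^2$. After dividing $P_j-z$ by $\theta_j$, we may assume that $\theta_j=1$.
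Put $M_j=GP_jG^{-1}$ and $M=GPG^{-1}$. Let $z_j\to z$, with $|z_j|\le\varrho$.

We have
\[
\Re(G\square G^{-1}u,u)\ge\tfrac12\|u\|_1^2-C\|u\|^2 .
\]
Also $G(W_j-W)G^{-1}\to0$ in norm. If $f=(M_j+K-z_j)u$ and $j$ is large, \eqref{eq:coer}
gives
\begin{equation}\label{eq:energy}
\|u\|^2+\tfrac12\e_j\|u\|_1^2\le\Re(f,u).
\end{equation}
The adjoint satisfies the same estimate. Therefore $R_j=(M_j+K-z_j)^{-1}$ exists, and
$\|R_j\|\le1$. Similarly, $R=(M+K-z)^{-1}$ exists.

For $u\in\Omega$, we have $R_j(M+K-z)u\to u$. Since $\Omega$ is a core, $R_j\to R$
strongly. In the same way, $R_j^*\to R^*$ strongly.

We claim that $KR_j$ is bounded from $L^2$ to $H^{1/2}$, uniformly in $j$. Let $\Phi$ be a
scalar operator of order $0$, microsupported in a closed cone on which
$\langle\xi,Z\rangle$ has a fixed sign. Put $w=\Phi u$. By G\aa rding's inequality,
\[
\|w\|_{1/2}^2\le C|\Im(L_Zw,w)|+C\|u\|^2 .
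\]
Apply $\Phi$ to the equation $f=(M_j+K-z_j)u$, and take the product with $w$. The
commutator of $\Phi$ with $M+K$ is bounded on $L^2$. The term $M-L_Z$ contributes at most
$C\|w\|_{1/4}^2$, and the viscous term at most $C\e_j\|u\|_1^2$. Thus
\[
|\Im(L_Zw,w)|\le C\big(\|f\|\,\|u\|+\|u\|^2+\e_j\|u\|_1^2+\|w\|_{1/4}^2\big).
\]
By interpolation and by \eqref{eq:energy}, we get $\|w\|_{1/2}\le C\|f\|$. Up to a
smoothing operator, $K=K(\Phi_++\Phi_-)$ for two such operators $\Phi_\pm$. This proves the
claim.

It follows that $KR$ is compact, and that $KR_j\to KR$ in norm. Indeed, let $f_j$ be a
bounded sequence. Then $(KR_j-KR)f_j$ tends weakly to $0$, because the adjoints converge
strongly. This sequence also stays in a compact subset of $L^2$, and so it tends to $0$.

Now take $|z|=r$. Since $M-z=(1-KR)(M+K-z)$, the operator $1-KR$ is invertible. So is
$1-KR_j$ for large $j$, and
\begin{equation}\label{eq:resolvent}
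(M_j-z_j)^{-1}=R_j+R_jKR_j(1-KR_j)^{-1}.
\end{equation}
The last term converges in norm, because $R_j\to R$ strongly and $KR$ is compact. As the
sequence $z_j$ was arbitrary, the invertibility and the convergence are uniform on the
circle. The first term in \eqref{eq:resolvent} is holomorphic in the disk, and does not
contribute to the Riesz integral. Hence $\Pi_j\to\Pi$ in norm.
\end{proof}

If $W_j$ and $W$ preserve the degree, the theorem applies in each degree separately.

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:proof}
Let $\Sigma$ be the finite set consisting of $0$ and of the positive real resonances, in
all degrees. Take $S\ge S_0$ with $S>\max\Sigma+1$. Choose $r\in\,]0,1[$ so that:
\begin{itemize}
\item every resonance at distance at most $2r$ from $[0,S]$ belongs to $\Sigma$;
\item distinct points of $\Sigma$ are more than $4r$ apart.
\end{itemize}

By \eqref{eq:D0} and \eqref{eq:sq}, Theorem \ref{thm:stab} applies to $D^2_{\e_j,s_j}$
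whenever $\e_j\to0$ and $s_j\to s$, with limit $D^2_{0,s}$. By compactness, its conclusion
on the spectrum holds uniformly for $s$ in a closed interval. In what follows, $\e>0$ is
small enough for finitely many such statements to hold, and $\e\le1/S$. We write
$\eta(s)=\eta(D_{\e,s})$.

\smallskip
\noindent\emph{Step 1: away from $\Sigma$.}
If $s\in[0,S]$ is at distance at least $r/2$ from $\Sigma$, then $D_{0,s}^2$ has no
spectrum in $|z|\le r/4$. The same is then true of $D^2_{\e,s}$. By Proposition
\ref{prop:var}, $\eta(s)$ is locally constant on this set of $s$.

\smallskip
\noindent\emph{Step 2: near a point of $\Sigma$.}
Let $\sigma\in\Sigma$, and let $s\ge0$ with $|s-\sigma|\le r/2$. The circle $|z|=r$ avoids
the spectrum of $D^2_{0,s}$, and encloses no point of it other than $s-\sigma$. By Theorem
\ref{thm:stab} and Proposition \ref{prop:trunc}, $\xi_r(D_{\e,s})$ does not depend on such
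$s$.

Now fix $s=\sigma\pm r/2$, with $s>0$. Let $\Pi_\e$ be the Riesz projector of $D^2_{\e,s}$
on $|z|<r$, for $\e\ge0$. On $\Omega^+$, consider the form
\[
\beta_\e(u,v)=q_{D_{\e,s}}(\Pi_\e u,\Pi_\e v)=\{\Pi_\e u,D_{\e,s}v\}.
\]
Since $\Pi_\e\Omega$ is the full range of $\Pi_\e$, the signature of $\beta_\e$ is that of
$q_{D_{\e,s}}$ on the even or odd part $E_r(D^2_{\e,s})^+$ of this range. The two parts are
in duality, so that $\rk\beta_\e\le\frac12\rk\Pi_\e$, with equality for $\e=0$.

By Theorem \ref{thm:stab}, $\beta_\e\to\beta_0$ pointwise, and $\rk\Pi_\e=\rk\Pi_0$.
Propositions \ref{prop:lin} (1) and \ref{prop:local} then give
$\sign\beta_\e=\pm\sign B_\sigma$. By \eqref{eq:xi}, we obtain
\begin{align}
\eta(\sigma+r/2)-\eta(\sigma-r/2)&=2\sign B_\sigma\qquad\text{for }\sigma>0,
\label{eq:jump}\\
\eta(r/2)&=\xi_r(D_{\e,0})+\sign B_0 .\label{eq:first}
\end{align}

\smallskip
\noindent\emph{Step 3: the end $s=0$.}
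Let $\Pi'_\e$ be the Riesz projector of $L_Z+\e\square$ on $|z|<r$. By Theorem
\ref{thm:stab}, it converges in each degree to the projector on $\cD_0$. On $\Omega^m$, the
forms
\[
Q(\Pi'_\e u,\Pi'_\e v)=\{\Pi'_\e u,dv\}
\]
thus converge pointwise. By \eqref{eq:rank}, their rank is $\rk Q_0$. Proposition
\ref{prop:lin} (1) and Theorem \ref{thm:zero} give
\begin{equation}\label{eq:start}
\xi_r(D_{\e,0})=\eta_\iota(Y,F)-\sign Q_0 .
\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.}
By Theorem \ref{thm:large}, $\eta(S)=0$. Combining Step 1 with
\eqref{eq:jump}--\eqref{eq:start}, we get
\[
0=\eta_\iota(Y,F)-\sign Q_0+\sign B_0+2\sum_{\sigma>0}\sign B_\sigma ,
\]
which is \eqref{eq:main}.\qed

\section{Geodesic flows}\label{sec:geo}
To derive Theorems \ref{thm:euler} and \ref{thm:zeros}, we only have to evaluate
$\eta_\iota(Y,F)$. The tool is recalled in Subsection \ref{sub:G}. The two theorems are
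proved in Subsections \ref{sub:euler} and \ref{sub:surf}.

\subsection{The equivariant signature theorem}\label{sub:G}
Let $\mathcal W$ be the disk bundle of an oriented Euclidean vector bundle over a compact
connected oriented manifold $X$. Assume that the rank of the bundle is equal to $\dim X$,
and that it is even. Let $e$ be its Euler number. Let $F_0$ be a flat Hermitian bundle on
$X$, pulled back to $\mathcal W$.

Let $\rho$ be a fibrewise rotation of finite order and of angle $\theta\notin2\pi\Z$, with
$\theta=\pi$ unless $\dim X=2$. It acts on $F_0$ in the obvious way. The equivariant
signature theorem \cite[Section 6]{AS}, in its version for manifolds with boundary
\cite{APS2,Donnelly}, states that for any invariant metric on $\partial\mathcal W$,
\begin{equation}\label{eq:G}
\eta_\rho(\partial\mathcal W,F_0)=\frac{\rk F_0\cdot e}{\sin^2(\theta/2)}
-\sign(\rho,\mathcal W,F_0).
\end{equation}
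Here $\eta_\rho$ is the equivariant eta invariant of the odd signature operator, and the
first term on the right is the contribution of the fixed zero section.

The middle homology of $\mathcal W$ with coefficients in $F_0$ is $H^0(X,F_0)$. The
rotation acts trivially on it, and the intersection form is $e$ times a positive definite
form. Therefore
\begin{equation}\label{eq:sW}
\sign(\rho,\mathcal W,F_0)=\sgn e\cdot\dim H^0(X,F_0).
\end{equation}

\subsection{The Euler characteristic}\label{sub:euler}
\begin{proof}[Proof of Theorem \ref{thm:euler}]
Let $\mathcal W$ be the disk bundle of $TX$, and let $\rho=-1$. Then $e=\chi(X)$, and
$\rho$ restricts to $\iota$ on $Y=SX$. By Subsection \ref{sub:inv} and by \eqref{eq:G},
\eqref{eq:sW},
\[
\pm\eta_\iota(Y,F)=\rk F\cdot\chi(X)-\sgn\chi(X)\cdot\dim H^0(X,F).
\]
Theorem \ref{thm:main} now gives \eqref{eq:euler}. We have
$|\sign B_\sigma|\le\dim\cR_\sigma^m$. By \eqref{eq:dim},
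$|\sign Q_0|\le\dim\cR^m_0+\dim\cR_0^{m-1}$. This yields \eqref{eq:count}.
\end{proof}

\subsection{Real zeros of the zeta function on surfaces}\label{sub:surf}
We make the assumptions of Theorem \ref{thm:zeros}, and we put $p=2g-2$. Parallel transport
along a half turn of the fibre lifts $\iota$ to $F$. After multiplication by a constant of
modulus $1$, this lift is an involution.

\begin{proposition}\label{prop:circle}
We have $|\eta_\iota(SX,F)|=|p-2a|$.
\end{proposition}
\begin{proof}
The Euler number of $Y=SX$ is $-p$. Hence $Y$ has a fibrewise cyclic cover $\widehat Y$ of
degree $p$, which is a circle bundle with Euler number $-1$. The pull-back of $F$ has
trivial holonomy along the fibres of $\widehat Y$, and so it comes from a flat Hermitian
line bundle $F_0$ on $X$.

Let $\rho$ be the rotation of $\widehat Y$ by the angle $\pi/p$. It covers $\iota$, and
$\rho^2$ generates the deck group. For one of the two choices
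$\zeta=e^{\pm\pi\sqrt{-1}/p}$, the space $\Omega(Y,F)$ is the eigenspace of $\rho^{2*}$ in
$\Omega(\widehat Y,F_0)$ with eigenvalue $\zeta^{2a}$. On this eigenspace,
$\iota^*=\pm\zeta^{-a}\rho^*$. By inserting the projector on the eigenspace, we get
\[
\pm\eta_\iota(Y,F)=\frac1p\sum_{j}\zeta^{-aj}\eta_{\rho^j}(\widehat Y,F_0),
\]
where $j$ runs over the odd classes in $\Z/2p\Z$.

We use \eqref{eq:G}. The term \eqref{eq:sW} does not depend on $j$. It does not contribute,
because $\sum_j\zeta^{-aj}=0$ for $0<a<p$. Thus
\begin{equation}\label{eq:fourier}
\pm\eta_\iota(Y,F)=\frac1p\sum_j\frac{\zeta^{-aj}}{\sin^2(\pi j/2p)} .
\end{equation}

Let $T$ be the function on $\Z/2p\Z$ given by $T(k)=p-2|k|$ for $|k|\le p$. It has mean
$0$, and its second difference is $4(\delta_p-\delta_0)$. Its Fourier transform
$\sum_kT(k)\zeta^{kj}$ is therefore $2/\sin^2(\pi j/2p)$ for odd $j$, and $0$ for even
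$j$. By Fourier inversion, the right-hand side of \eqref{eq:fourier} is $T(a)=p-2a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
Since the holonomy of $F$ along the fibre is nontrivial, $H(SX,F)=0$. For a volume
preserving Anosov flow in dimension $3$ and an acyclic flat Hermitian bundle, $0$ is not a
resonance in any degree \cite[Section 7]{DGRS}. Hence $\cD_0=0$. By Theorem \ref{thm:main}
and Proposition \ref{prop:circle},
\begin{equation}\label{eq:RR}
\Big|\sum_{\sigma>0}\sign B_\sigma\Big|=|g-1-a| .
\end{equation}

The flow preserves the Liouville measure and the differential of the contact form. The
operator $L_Z$ is thus skew-adjoint in $L^2$ on sections of $F$, and on $2$-forms
annihilated by $i_Z$. It follows that $\cR^0_\sigma=\cR^2_\sigma=0$ for $\sigma>0$. By
Theorem \ref{thm:known} (3) and by \eqref{eq:dim}, the order of $R_{Z,F}$ at $\sigma>0$ is
$\dim\cR^1_\sigma$.

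Since $B_\sigma$ is nondegenerate, this dimension is at least $|\sign B_\sigma|$, and has
the same parity. The theorem now follows from \eqref{eq:RR}.
\end{proof}

\begin{thebibliography}{CDDP22}
\bibitem[APS75]{APS2} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, \emph{Spectral asymmetry
and Riemannian geometry. II}, Math. Proc. Cambridge Philos. Soc. \textbf{78} (1975),
405--432.
\bibitem[APS76]{APS3} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, \emph{Spectral asymmetry
and Riemannian geometry. III}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976),
71--99.
\bibitem[AS68]{AS} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators.
III}, Ann. of Math. \textbf{87} (1968), 546--604.
\bibitem[BL26]{BL} S.~Becker and B.~Lawton, \emph{Counterexamples to the ordinary Fried
conjecture near hyperbolic metrics}, arXiv:2610.22281.
\bibitem[BS24]{BS} J.-M. Bismut and S.~Shen, \emph{Anosov vector fields and Fried
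sections}, arXiv preprint, 2024.
\bibitem[CDDP22]{CDDP} M.~Ceki\'c, B.~Delarue, S.~Dyatlov and G.~P. Paternain, \emph{The
Ruelle zeta function at zero for nearly hyperbolic $3$-manifolds}, Invent. Math.
\textbf{229} (2022), 303--394.
\bibitem[CD24]{CD} Y.~Chaubet and N.~V. Dang, \emph{Dynamical torsion for contact Anosov
flows}, Anal. PDE \textbf{17} (2024); arXiv:1911.09931.
\bibitem[DGRS20]{DGRS} N.~V. Dang, C.~Guillarmou, G.~Rivi\`ere and S.~Shen, \emph{The Fried
conjecture in small dimensions}, Invent. Math. \textbf{220} (2020), 525--579.
\bibitem[DR20]{DR} N.~V. Dang and G.~Rivi\`ere, \emph{Topology of Pollicott--Ruelle
resonant states}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020);
arXiv:1703.08037.
\bibitem[Do78]{Donnelly} H.~Donnelly, \emph{Eta invariants for $G$-spaces}, Indiana Univ.
Math. J. \textbf{27} (1978), 889--918.
\bibitem[DZ15]{DZ15} S.~Dyatlov and M.~Zworski, \emph{Stochastic stability of
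Pollicott--Ruelle resonances}, Nonlinearity \textbf{28} (2015), 3511--3533.
\bibitem[DZ16]{DZ16} S.~Dyatlov and M.~Zworski, \emph{Dynamical zeta functions for Anosov
flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016),
543--577.
\bibitem[DZ17]{DZ17} S.~Dyatlov and M.~Zworski, \emph{Ruelle zeta function at zero for
surfaces}, Invent. Math. \textbf{210} (2017), 211--229.
\bibitem[FS11]{FS} F.~Faure and J.~Sj\"ostrand, \emph{Upper bound on the density of Ruelle
resonances for Anosov flows}, Comm. Math. Phys. \textbf{308} (2011), 325--364.
\bibitem[Fr87]{Fried} D.~Fried, \emph{Lefschetz formulas for flows}, Contemp. Math.
\textbf{58}, Part III (1987), 19--69.
\bibitem[GLP13]{GLP} P.~Giulietti, C.~Liverani and M.~Pollicott, \emph{Anosov flows and
dynamical zeta functions}, Ann. of Math. \textbf{178} (2013), 687--773.
\bibitem[GLR05]{GLR} I.~Gohberg, P.~Lancaster and L.~Rodman, \emph{Indefinite linear
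algebra and applications}, Birkh\"auser, 2005.
\bibitem[He76]{Hejhal} D.~A. Hejhal, \emph{The Selberg trace formula for
$\mathrm{PSL}(2,\R)$. I, II}, Lecture Notes in Math. \textbf{548}, \textbf{1001}, Springer,
1976, 1983.
\bibitem[Li26]{Li} Y.~Li, \emph{Equivariant eta-invariants and symmetric spaces},
arXiv:2612.01658.
\bibitem[Mi78]{Millson} J.~J. Millson, \emph{Closed geodesics and the $\eta$-invariant},
Ann. of Math. \textbf{108} (1978), 1--39.
\bibitem[MS89]{MS} H.~Moscovici and R.~J. Stanton, \emph{Eta invariants of Dirac operators
on locally symmetric manifolds}, Invent. Math. \textbf{95} (1989), 629--666.
\bibitem[Wi82]{Witten} E.~Witten, \emph{Supersymmetry and Morse theory}, J. Differential
Geom. \textbf{17} (1982), 661--692.
\end{thebibliography}
\end{document}
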